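\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\begin{document}

\begin{center}
{\bf Conical symplectic resolutions are unirational}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}

\begin{center}
{\bf \S 1. Introduction}.
\end{center}

Let $(X,\omega)$ be a conical symplectic variety of dimension $2n$. Thus $X=\mathrm{Spec}\,R$ is a symplectic variety, $R=\oplus_{i\geq 0}R_i$ with $R_0=\mathbf{C}$, and $\omega$ is homogeneous of weight $l>0$. Suppose that $X$ has a projective symplectic resolution. In [Part I] Namikawa proved that $X$ is a toric hyperk\"{a}hler variety if it carries an effective Hamiltonian action of an $n$-dimensional torus commuting with the conical action. In [Part II] he made the isomorphism algebraic when $l=2$. A toric hyperk\"{a}hler variety is birational, as a symplectic variety, to $\mathbf{C}^{2n}$.

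Without the torus no classification is known, and one would like to know how far $X$ can be from $\mathbf{C}^{2n}$. To our knowledge, the best general result is that $X$ is rationally connected; this follows from [Zh], since $X$ is a cone over a log Fano pair. Rational parametrizations have been available only through special features of $X$: a Hamiltonian torus action on the resolution with isolated fixed points ([BB]), or a presentation as a finite quotient, a nilpotent orbit closure or a quiver variety (cf. [Sc]). In this article we construct a rational parametrization by Darboux coordinates in general, with no group action other than the conical one.

The idea of the proof is as follows. We work on the total space $\mathcal{X}$ of the universal Poisson deformation. On each small resolution of $\mathcal{X}$, the conical flow carries a general point to a projective variety $F$ of fixed points, and the general fibre of this limit map is an affine space. A single such fibration only reduces the problem to $F$. However, the flops of $\mathcal{X}$ give different fibrations of the same variety. A rational function constant along all of them would define a divisor which is anti-nef on no flop, whereas the nef cones of the flops cover the whole Picard space. Hence chains of affine spaces sweep out $\mathcal{X}$, and $F$ is unirational. A graded Darboux lemma then carries the result back to $(X,\omega)$.

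Here is the precise statement.
\vspace{0.2cm}

{\bf Theorem}. {\em Let $(X,\omega)$ be a conical symplectic variety of dimension $2n$. Assume that $X$ has a projective symplectic resolution or, more generally, a $\mathbf{Q}$-factorial terminalization with only quotient singularities.}

(1) {\em $X$ is unirational. More precisely, there is a dominant rational map}
$$\varphi:\mathbf{C}^{2n}\dashrightarrow X \qquad \mbox{\em with}\qquad \varphi^*\omega=\sum_{i=1}^n dP_i\wedge dQ_i,$$
{\em where $P_i,Q_i$ are the coordinates of $\mathbf{C}^{2n}$.}

{\em When $X$ has a projective symplectic resolution, the following also hold.}

(2) {\em Let $T$ be a torus, possibly trivial, with an effective Hamiltonian action on $X$ commuting with the conical action. Then $\varphi$ can be chosen equivariant for a linear action of $\mathbf{C}^*\times T$ on $\mathbf{C}^{2n}$. If $\dim T\geq n-2$, it can moreover be chosen birational.}

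(3) {\em Assertion {\rm (1)} holds for every member $(X_\lambda,\omega_\lambda)$ of the universal Poisson deformation of $X$.}
\vspace{0.2cm}

There is a quantum counterpart, which is a weak form of the Gelfand--Kirillov property. Let $Y\to X$ be a projective symplectic resolution with $l=2$, and let $\mathcal{D}$ be a graded quantization of $Y$ over $\mathbf{C}[[h]]$ in the sense of [Lo]. Let $\mathcal{A}$ be the quotient by $h-1$ of the algebra of $\mathbf{C}^*$-finite global sections of $\mathcal{D}$.
\vspace{0.2cm}

{\bf Corollary}. {\em The algebra $\mathcal{A}$ embeds in the skew field of fractions of the $n$-th Weyl algebra.}
\vspace{0.2cm}

In the generality of (1), ``unirational'' cannot be improved to ``stably rational''. By [Sa] there is a faithful representation $V$ of a finite group $G$ such that $V/G$ is not stably rational. Then $(V\oplus V^*)^{\oplus 2}/G$ is a $\mathbf{Q}$-factorial terminal conical symplectic variety, and it is stably birational to $V/G$. We do not know whether $X$ is always rational when it has a symplectic resolution. Nor do we know whether (1) holds with no condition on the terminalization.

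The symplectic input to the proof is the chamber structure of [Na 3], which builds on [BPW]. The passage from ``no common invariants'' to unirationality is modelled on [AFKKZ, Proposition 5.1], where it is carried out for actions of the additive group; see also [BKK]. The new point is that flops supply enough fibrations (Lemma 3).
\vspace{0.2cm}

\begin{center}
{\bf \S 2. Proof of Theorem}.
\end{center}

A {\em cone} over a field $k$ is the spectrum of a finitely generated normal graded domain $S=\oplus_{i\geq0}S_i$ with $S_0=k$. We put $S_+:=\oplus_{i>0}S_i$. In characteristic zero a cone is geometrically integral, because it is normal, connected and has a rational point. A birational morphism is {\em small} if its exceptional locus has codimension at least two.
\vspace{0.2cm}

(2.1) Let $\mathcal{X}$ be a cone over $\mathbf{C}$ with function field $K$. Let $\mathcal{Y}\to\mathcal{X}$ be a $\mathbf{C}^*$-equivariant projective birational morphism with $\mathcal{Y}$ normal. We recall the open cell of the Bia{\l}ynicki-Birula decomposition of $\mathcal{Y}$.

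By properness, the orbit map $\mathrm{Spec}\,K[\sigma,\sigma^{-1}]\to\mathcal{Y}$ of the generic point extends to $\mathrm{Spec}\,K[\sigma]$. Let $\eta$ be the image of the point $\sigma=0$, and let $F$ be the closure of $\eta$. Then $F$ consists of fixed points and lies over the vertex of $\mathcal{X}$. In particular $F$ is projective. We call it the {\em source} of $\mathcal{Y}$.

By Sumihiro's theorem, $\eta$ has an invariant affine neighbourhood $\mathrm{Spec}\,A$. The extended orbit map gives a graded injection $A\to K[\sigma]$. Hence $A$ is non-negatively graded and $\eta$ is the prime ideal $A_+$. Thus $F\cap\mathrm{Spec}\,A=\mathrm{Spec}\,A_0$, and the inclusion $A_0\subset A$ defines the map
$$\rho:\mathrm{Spec}\,A\to\mathrm{Spec}\,A_0,\qquad \rho(y)=\lim_{\sigma\to0}\sigma\cdot y.$$
Being open and invariant, $\mathrm{Spec}\,A$ contains every point whose limit lies in $\mathrm{Spec}\,A_0$. We regard $\mathbf{C}(F)$ as a subfield of $K$ by means of $\rho$. The generic fibre
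$$V:=\mathrm{Spec}\,(A\otimes_{A_0}\mathbf{C}(F))$$
of $\rho$ is a cone over $\mathbf{C}(F)$.

If $\mathcal{Y}$ is smooth, then $V$ is smooth at its vertex, so its coordinate ring is a graded polynomial ring. If $\mathcal{Y}$ has only quotient singularities, then so does the geometric generic fibre of $\rho$. To see this, cover $\mathrm{Spec}\,A$ by \'{e}tale charts $M/G$ with $M$ smooth and $G$ finite, and apply generic smoothness to $M\to F$. For this case we need the following lemma.
\vspace{0.2cm}

{\bf Lemma 1}. {\em Let $V=\mathrm{Spec}\,S$ be a cone over a field $L$ of characteristic zero. Assume that $V_{\bar L}$ has only quotient singularities and that $V_{reg}$ has an $L$-point. Then there is a finite graded extension $S\subset B$, \'{e}tale over $V_{reg}$, where $B$ is a polynomial ring over $L$ on generators of positive rational degrees. In particular, $V$ is unirational over $L$.}
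\vspace{0.2cm}

{\em Proof}. First let $L=\mathbf{C}$. The germ of $V$ at the vertex is $(\mathbf{C}^N,0)/G$, where $G$ is a finite group without reflections. Since the action is contracting, $\pi_1(V_{reg})=G$. The normalization of $V$ in the universal covering of $V_{reg}$ therefore has exactly one point over the vertex, and it is smooth there. The $\mathbf{C}^*$-action lifts to it after composition with $\sigma\mapsto\sigma^{|G|}$. By the Lefschetz principle, the same statements hold for $V_{\bar L}$ in general.

The $L$-point splits the exact sequence of \'{e}tale fundamental groups
$$1\to G\to\pi_1(V_{reg})\to\mathrm{Gal}(\bar L/L)\to1.$$
The image of the splitting is an open subgroup. It defines a covering of $V_{reg}$ which becomes the universal covering over $\bar L$. Let $B$ be the normalization of $S$ in this covering. The Euler derivation of $S$ extends uniquely to $B$, because $B$ is normal and \'{e}tale over $S$ in codimension one. The extension is diagonalizable with non-negative rational eigenvalues, since this is true over $\bar L$. Thus $B$ is graded. We have $B_0=L$, because $B$ is finite over $S$ and geometrically integral. Finally $B$ is regular at $B_+$, so it is a polynomial ring. $\square$
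\vspace{0.2cm}

(2.2) The main step is the following criterion, in which no symplectic form appears.
\vspace{0.2cm}

{\bf Proposition 2}. {\em Let $\mathcal{X}$ be a cone over $\mathbf{C}$. Assume that for every Weil divisor $D$ on $\mathcal{X}$ there is a small $\mathbf{C}^*$-equivariant projective birational morphism $\mathcal{Y}\to\mathcal{X}$ such that $\mathcal{Y}$ has only quotient singularities and the proper transform of $-D$ is nef over $\mathcal{X}$. Then $\mathcal{X}$ is unirational.}
\vspace{0.2cm}

The nefness makes sense because quotient singularities are $\mathbf{Q}$-factorial. Let $\{\mathcal{Y}_j\}_{j\in J}$ be the modifications which occur in the assumption. Let $F_j$, $\rho_j$ and $V_j$ be the objects of (2.1) for $\mathcal{Y}_j$, and put $K_j:=\mathbf{C}(F_j)\subset K$.
\vspace{0.2cm}

{\bf Lemma 3}. $\bigcap_{j\in J}K_j=\mathbf{C}$.
\vspace{0.2cm}

{\em Proof}. Suppose that $g\in\bigcap K_j$ is not constant, and let $D$ be its polar divisor on $\mathcal{X}$. Choose $j$ such that the proper transform $-D_j$ of $-D$ is nef on $\mathcal{Y}_j$. Since $\mathcal{Y}_j\to\mathcal{X}$ is small, $D_j$ is the polar divisor of $g$ on $\mathcal{Y}_j$.

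As $g\in K_j$, we have $g=\bar g\circ\rho_j$ for a non-constant rational function $\bar g$ on $F_j$. Hence $g$ is regular on $\mathcal{Y}_j$ at a general point of $F_j$, and it restricts to $\bar g$ there. Choose two such points $y,y'$ with $g(y)\neq g(y')$. Let $D'$ be the divisor of zeros of $g-g(y)$ on $\mathcal{Y}_j$. It is effective and linearly equivalent to $D_j$, and it contains $y$ but not $y'$.

Since $F_j$ is an irreducible projective variety, it contains an irreducible complete curve $\Gamma$ through $y$ and $y'$. Then $(D_j,\Gamma)=(D',\Gamma)>0$. But $\Gamma$ is contracted to the vertex of $\mathcal{X}$, so this contradicts the nefness of $-D_j$. $\square$
\vspace{0.2cm}

{\em Proof of Proposition 2}. For each $j$ choose a non-empty open subset $U_j\subset\mathcal{X}_{reg}$, over which $\mathcal{Y}_j\to\mathcal{X}$ is an isomorphism, such that $\rho_j:U_j\to F_j$ is a flat morphism whose non-empty fibres are geometrically irreducible. This is possible because $V_j$ is geometrically integral.

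Let $\Omega$ be an algebraic closure of $K$. We extend scalars from $\mathbf{C}$ to $\Omega$ in $U_j$, $F_j$ and $\rho_j$, keeping the same notation. Let $x\in\mathcal{X}(\Omega)$ be the point given by the inclusion $K\subset\Omega$. It lies in every $U_j$. We call a closed subset $Z\subset\mathcal{X}_\Omega$ {\em saturated} if $Z\cap U_j$ is a union of fibres of $\rho_j$ for every $j$.

Let $Z\subset\mathcal{X}_\Omega$ be an irreducible closed subvariety containing $x$. Consider
$$I:=(Z\cap U_j)\times_{F_j}U_j .$$
The first projection of $I$ is flat and surjective with geometrically irreducible fibres. Hence $I$ is irreducible. Let $Z^{(j)}\subset\mathcal{X}_\Omega$ be the closure of the image of the second projection. It is irreducible and contains $Z$, and it is the closure of the union of the fibres of $\rho_j$ which meet $Z$.

We claim that $Z^{(j)}$ is unirational over $\Omega$ if $Z$ is. Since $x\in Z$, the generic point of $Z$ maps to the generic point of the $\mathbf{C}$-scheme $\mathcal{X}$. This gives embeddings $K_j\subset K\to\Omega(Z)$. The generic fibre of $I\to Z$ is then an open subset of $V_j\otimes_{K_j}\Omega(Z)$, and the diagonal gives a smooth $\Omega(Z)$-point on it. By Lemma 1 this fibre is unirational over $\Omega(Z)$. So if $Z$ is unirational, then so are $I$ and $Z^{(j)}$.

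Now start with $\{x\}$ and apply finitely many of the operations $Z\mapsto Z^{(j)}$. Among all the subvarieties obtained in this way, let $Z$ be one of maximal dimension. It is unirational over $\Omega$. It is saturated, because $Z^{(j)}=Z$ for all $j$. By induction on the number of operations, $Z$ is contained in every saturated closed subset which contains $x$.

Fix $j$ and let $\gamma\in\mathrm{Aut}(\Omega/K_j)$. All the maps $\rho_i$ are defined over $\mathbf{C}$, so $\gamma(Z)$ is saturated. It contains $\gamma(x)$, and $\rho_j(\gamma(x))=\rho_j(x)$ because $\gamma$ fixes $K_j$. Hence $\gamma(Z)$ contains $x$. It follows that $Z\subset\gamma(Z)$, and so $Z=\gamma(Z)$ by dimension.

Let $k$, with $\mathbf{C}\subset k\subset\Omega$, be the smallest field of definition of $Z$. An automorphism of $\Omega$ over $\mathbf{C}$ which preserves $Z$ fixes $k$ pointwise. The fixed field of $\mathrm{Aut}(\Omega/K_j)$ is $K_j$. Therefore $k\subset K_j$ for all $j$, and $k=\mathbf{C}$ by Lemma 3. A closed subset which is defined over $\mathbf{C}$ and contains $x$ is the whole of $\mathcal{X}_\Omega$. Thus $\mathcal{X}_\Omega=Z$ is unirational over $\Omega$.

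A dominant rational map from an affine space to $\mathcal{X}_\Omega$ is defined over a finitely generated $\mathbf{C}$-subalgebra of $\Omega$. Specializing it at a general closed point, we see that $\mathcal{X}$ is unirational. $\square$
\vspace{0.2cm}

(2.3) We return to $(X,\omega)$. Let $\pi:Y\to X$ be a $\mathbf{Q}$-factorial terminalization with only quotient singularities, and put $H:=H^2(Y,\mathbf{C})$. Let $f:\mathcal{Y}\to H$ be the universal Poisson deformation of $Y$. The universal Poisson deformation of $X$ has base $H/W$ for a finite group $W$; let $\mathcal{X}\to H$ be its pull-back to $H$. We use the following results of Namikawa. They are collected in [Na 3, \S 2], with the case of singular $Y$ in Remark 10 there; see also [Na 1], [Na 2].
\vspace{0.15cm}

(a) $\mathcal{X}$ is a cone, and the linear functions on $H$ have weight $l$. There is a $\mathbf{C}^*$-equivariant projective morphism $\mathcal{Y}\to\mathcal{X}$ over $H$ which extends $\pi$. The induced map of fibres $Y_\lambda\to X_\lambda$ is birational for every $\lambda\in H$, and is an isomorphism for general $\lambda$. In particular $\mathcal{Y}\to\mathcal{X}$ is small.

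(b) For each $y\in Y$, the analytic germ $(\mathcal{Y},y)$ is isomorphic over $H$ to $(Y,y)\times(H,0)$.

(c) Let $Y_k$ run through the $\mathbf{Q}$-factorial terminalizations of $X$, with universal Poisson deformations $\mathcal{Y}_k\to\mathcal{X}$. For $w\in W$, let $\mathcal{Y}_{k,w}\to\mathcal{X}$ be the twist of $\mathcal{Y}_k\to\mathcal{X}$ by the action of $w$ on $\mathcal{X}$. The nef cones of the $\mathcal{Y}_{k,w}$ over $\mathcal{X}$ cover $H^2(\mathcal{Y},\mathbf{R})=H^2(Y,\mathbf{R})$ ([Na 3, Corollary 7 and Main Theorem (ii)]).

(d) Any two $Y_k$ have locally trivial deformations to a common variety, and so have the same kind of singularities ([Na 1, Corollary 25]).

(e) If $Y$ is smooth, then $f$ is a $C^\infty$ fibre bundle and carries a relative symplectic form of weight $l$. The space $H^2(\mathcal{Y},\mathbf{C})$ is spanned by Chern classes of line bundles, and hence so is each $H^2(Y_\lambda,\mathbf{C})$.
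\vspace{0.15cm}

By (d), every $Y_k$ has only quotient singularities. By (b), the same is true of $\mathcal{Y}_k$ near $Y_k$. It is then true everywhere on $\mathcal{Y}_k$, because every $\mathbf{C}^*$-orbit has a limit in $Y_k$. The twists $\mathcal{Y}_{k,w}$ are isomorphic to $\mathcal{Y}_k$ as $\mathbf{C}^*$-varieties. Thus (a) and (c) show that $\mathcal{X}$ satisfies the assumption of Proposition 2. We conclude that
$$\mathcal{X}\ \mbox{\em and}\ \mathcal{Y}\ \mbox{\em are unirational}.$$

(2.4) To pass to the fibres of $f$ we need a graded form of the Darboux theorem.
\vspace{0.2cm}

{\bf Lemma 4}. {\em Let $L$ be a finitely generated field over $\mathbf{C}$ with transcendence basis $q_1,\dots,q_d$. Let $B=L[z_1,\dots,z_s]$ be a polynomial ring, graded so that $L$ has degree $0$ and the $z_j$ have positive rational degrees, and let $d+s=2n$. Let $\omega_0\in\Omega^2_{B/\mathbf{C}}$ be closed, nondegenerate and homogeneous of degree $l>0$. Then there are homogeneous elements $P_i,Q_i\in B$ $(1\leq i\leq n)$, with $Q_i=q_i$ for $i\leq d$, such that}
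$$\omega_0=\sum_{i=1}^n dP_i\wedge dQ_i,\qquad B=L[Q_{d+1},\dots,Q_n,P_1,\dots,P_n].$$
{\em If a torus acts on the graded $L$-algebra $B$ and $\omega_0$ is a weight vector, then the $P_i$ and $Q_i$ can be taken to be weight vectors.}
\vspace{0.2cm}

{\em Proof}. The differentials of the $q_i$ and $z_j$ form a basis of $\Omega^1_{B/\mathbf{C}}$. Modulo $B_+$, the form $\omega_0$ gives a perfect pairing between degree $a$ and degree $l-a$. So the $2n$ elements $q_i,z_j$ fall into three groups:
$$u_1,\dots,u_e\ \ (\deg<l/2),\qquad v_1,\dots,v_e\ \ (\deg>l/2),\qquad w_1,\dots,w_{2m}\ \ (\deg=l/2).$$
Here $e+m=n$, and we take $u_i=q_i$ for $i\leq d$. The coefficients of $dw_j\wedge dw_k$ in $\omega_0$ lie in $L$ and form a nondegenerate alternating matrix. After an $L$-linear change of variables we may assume that the $w_k$ are $x_1,\dots,x_m,y_1,\dots,y_m$, and that this part of $\omega_0$ is $\sum dy_k\wedge dx_k$.

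Let $\xi$ be the Euler derivation of $B$ and put $\theta:=l^{-1}\,\xi\rfloor\omega_0$. Then $d\theta=\omega_0$. Comparing degrees, we find
$$\theta=\sum a_i\,du_i+\sum b_j\,dv_j+\sum c_k\,dw_k+\frac12\sum(y_k\,dx_k-x_k\,dy_k),$$
where $a_i\in B$, and $b_j,c_k$ lie in the $L$-algebra generated by the $u_i$. In particular, $db_j$ and $dc_k$ are linear combinations of the $du_i$. Modulo exact forms we may replace $b_j\,dv_j$ by $-v_j\,db_j$, replace $c_k\,dw_k$ by $-w_k\,dc_k$, and replace the last sum by $\sum y_k\,dx_k$. Therefore
$$\omega_0=\sum_{i=1}^e dP_i\wedge du_i+\sum_{k=1}^m dy_k\wedge dx_k$$
with $P_i$ homogeneous of degree $l-\deg u_i>0$. Put $Q_i:=u_i$ for $i\leq e$, and $Q_{e+k}:=x_k$, $P_{e+k}:=y_k$.

Since $\omega_0$ is nondegenerate, the $dP_i$ and $dQ_i$ form a basis of $\Omega^1_{B/\mathbf{C}}$. Hence $Q_{d+1},\dots,Q_n,P_1,\dots,P_n$ give a basis of $B_+/B_+^2$, and they generate $B$ over $L$.

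In the presence of a torus, start with weight vectors $z_j$ and choose the symplectic basis $x_k,y_k$ among weight vectors. All the remaining steps then preserve weights. $\square$
\vspace{0.2cm}

(2.5) We prove assertion (1). Apply (2.1) to $\mathcal{Y}\to\mathcal{X}$. The source $F$ lies in $Y$; put $d:=\dim F$.

By (2.3) there is a dominant rational map $\psi:\mathbf{C}^M\dashrightarrow\mathcal{Y}$. At a general point $a\in\mathbf{C}^M$, the map $\rho\circ\psi$ is a submersion and $\psi(a)\in\mathcal{Y}_{reg}$. Restrict $\psi$ to a $d$-dimensional affine subspace through $a$ which is transversal to the fibre of $\rho\circ\psi$. This gives a finite extension
$$\mathbf{C}(F)\subset L=\mathbf{C}(q_1,\dots,q_d)$$
together with an $L$-point of $V_{reg}$.

Let $B$ be the polynomial ring over $L$ given by Lemma 1 for $V\otimes_{\mathbf{C}(F)}L$. Spreading out, we get a non-empty affine open subset $E\subset\mathbf{C}^d$, \'{e}tale over $\mathrm{Spec}\,A_0$, and a morphism
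$$\Phi:E\times\mathbf{C}^N\longrightarrow E\times_{F}\mathrm{Spec}\,A\longrightarrow\mathcal{Y}.$$
The first arrow is finite, and $\Phi$ is \'{e}tale over $\mathcal{Y}_{reg}$.

Take $b\in E$ and put $y:=\Phi(b,0)\in F$. The germ of $\Phi$ at $(b,0)$ is a finite map from a smooth germ and is \'{e}tale in codimension one. So it induces the universal covering of the smooth part of $(\mathcal{Y},y)$. By (b), this covering is isomorphic over $H$ to
$$(\mathbf{C}^{2n},0)\times(H,0)\to(Y,y)\times(H,0).$$
Hence $f\circ\Phi$ is a submersion at $(b,0)$. Linear coordinates $t_1,\dots,t_r$ on $H$ lie in $B_+$, and they are therefore linearly independent in $B_+/B_+^2$. We can thus write
$$B=L[t_1,\dots,t_r,z_1,\dots,z_s],\qquad d+s=2n,$$
with homogeneous $z_j$. After shrinking $E$, we use $t_k$ and $z_j$ as the coordinates on $\mathbf{C}^N$.

Setting $t=0$, we obtain a quasi-finite morphism $\Phi_0:E\times\mathbf{C}^s\to Y$. It is \'{e}tale over $Y_{reg}$, because $Y_{reg}=Y\cap\mathcal{Y}_{reg}$ by (b). The inverse image of $\mathrm{Sing}(Y)$ has codimension at least two. So the pull-back of the symplectic form of $Y_{reg}$ extends to a symplectic form $\omega_0$ on $E\times\mathbf{C}^s$, homogeneous of degree $l$.

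Apply Lemma 4 to $L[z_1,\dots,z_s]$ and $\omega_0$. Since $L=\mathbf{C}(q_1,\dots,q_d)$, the functions $P_i,Q_i$ generate the function field of $E\times\mathbf{C}^s$. They define a birational map $\kappa:E\times\mathbf{C}^s\dashrightarrow\mathbf{C}^{2n}$. The map
$$\varphi:=\pi\circ\Phi_0\circ\kappa^{-1}$$
is dominant and satisfies $\varphi^*\omega=\sum dP_i\wedge dQ_i$. This proves (1).
\vspace{0.2cm}

(2.6) From now on $Y$ is smooth. Then $B=A\otimes_{A_0}L$, and no $L$-point has to be chosen. We may take for $L$ any finite extension of $\mathbf{C}(F)$ which is purely transcendental over $\mathbf{C}$. The degree of $\varphi$ is $[L:\mathbf{C}(F)]$.

We prove (2). The action of the connected group $\mathbf{C}^*\times T$ lifts to $Y$ (cf. [Na 1, Proposition A.7]). Choose a one-parameter subgroup of $\mathbf{C}^*\times T$, close in direction to the first factor, which has the same fixed points on $Y$ as the whole torus. It defines a new conical action, and we carry out (2.3) and (2.5) for this action.

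The torus $\mathbf{C}^*\times T$ now fixes $F$ pointwise. It therefore preserves $Y\cap\mathrm{Spec}\,A$, which is the set of points of $Y$ with limit in $\mathrm{Spec}\,A_0$. Hence it acts on the graded $L$-algebra $B/(t_1,\dots,t_r)$, and $\omega_0$ is a weight vector. By the last assertion of Lemma 4 we may take the $P_i,Q_i$ to be weight vectors. Then $\varphi$ is equivariant for a diagonal action on $\mathbf{C}^{2n}$.

For a general point $y\in F$, the tangent space of $Y$ at $y$ is a faithful symplectic representation of $T$. Its $T$-fixed part is thus a symplectic subspace of dimension at most $2(n-\dim T)$. This subspace contains the tangent space of $F$, which is isotropic because $\omega$ has non-zero weight. So $d\leq n-\dim T$. If $\dim T\geq n-2$, then the unirational variety $F$ has dimension at most two, and it is rational by the theorems of L\"{u}roth and Castelnuovo. Taking $L=\mathbf{C}(F)$, we get a birational $\varphi$. This proves (2).

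We prove (3). The pull-back by $\Phi$ of the relative symplectic form of $\mathcal{Y}/H$ is homogeneous of degree $l$, and each $t_k$ has degree $l$. So the pull-back has the form
$$\omega_0+\sum_k t_k\beta_k,$$
where the $\beta_k$ are closed 2-forms on $E$. Fix $\lambda=(\lambda_k)\in H$ and put $\beta:=\sum\lambda_k\beta_k$. Setting $t=\lambda$, we obtain an \'{e}tale morphism $\Phi_\lambda:E\times\mathbf{C}^s\to Y_\lambda$ which pulls back the symplectic form of $Y_\lambda$ to $\omega_0+\beta$.

As $\omega_0$ has positive degree, its pull-back to $E\times\{0\}$ vanishes. Hence $\beta$ is the pull-back of the symplectic form of $Y_\lambda$ by a morphism $E\to Y_\lambda$. By (e), the class of $\beta$ is a linear combination of Chern classes of finitely many line bundles on $E$. Shrink the affine variety $E$ so that these line bundles become trivial. By Grothendieck's comparison theorem for algebraic de Rham cohomology, we then have
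$$\beta=d\Big(\sum_{i=1}^d\alpha_i\,dq_i\Big),\qquad \alpha_i\in L.$$
Replace $P_i$ by $P_i+\alpha_i$ for $i\leq d$. The new functions $P_i,Q_i$ still generate the function field, and $\omega_0+\beta=\sum dP_i\wedge dQ_i$. Since $Y_\lambda\to X_\lambda$ is birational and symplectic, this proves (3) and completes the proof of the Theorem. $\square$
\vspace{0.2cm}

(2.7) Finally we prove the Corollary. We use the following facts from [BK] and [Lo, \S\S 2.2, 2.3]. A graded quantization of a smooth symplectic variety has a period in the second de Rham cohomology, compatible with restriction to open subsets. On an affine variety, the period determines the graded quantization up to an equivariant isomorphism. An even graded quantization has period zero.

Apply Lemma 4 to the generic fibre of $\rho:Y\cap\mathrm{Spec}\,A\to F$, this time with $L=\mathbf{C}(F)$. We get a non-empty affine open subset $F_0\subset F$ with \'{e}tale coordinates $q_1,\dots,q_d$, and a $\mathbf{C}^*$-equivariant symplectic isomorphism
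$$U_0:=Y\cap\rho^{-1}(F_0)\cong T^*F_0\times\mathbf{C}^{2(n-d)}.$$
Since $H^2(Y,\mathbf{C})$ is spanned by finitely many Chern classes, we may shrink $F_0$ so that its restriction to $H^2(U_0,\mathbf{C})=H^2(F_0,\mathbf{C})$ is zero. Then $\mathcal{D}|_{U_0}$ has period zero.

Let $\mathrm{Diff}$ denote the ring of differential operators. The algebra $\mathrm{Diff}(F_0\times\mathbf{C}^{n-d})$ also defines a graded quantization of $U_0$. This quantization is even, since $F_0\times\mathbf{C}^{n-d}$ has a nowhere vanishing volume form and we can take formal adjoints. So it is isomorphic to $\mathcal{D}|_{U_0}$. Restriction of sections now gives a homomorphism of filtered algebras
$$\mathcal{A}\to\mathrm{Diff}(F_0\times\mathbf{C}^{n-d}).$$
It is injective, because its associated graded map is the restriction of functions from $Y$ to $U_0$.

By (2.5), $\mathbf{C}(F)$ has a finite extension which is purely transcendental over $\mathbf{C}$. Hence the function field of $F_0\times\mathbf{C}^{n-d}$ has a finite extension of the form $\mathbf{C}(s_1,\dots,s_n)$. Differential operators extend uniquely to a finite field extension in characteristic zero. So $\mathcal{A}$ embeds in $\mathrm{Diff}(\mathbf{C}(s_1,\dots,s_n))$, which lies in the skew field of fractions of the $n$-th Weyl algebra. $\square$
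\vspace{0.5cm}

\begin{center}
{\bf References}
\end{center}

[Part I] Namikawa, Y.: Towards a characterization of toric hyperk\"{a}hler varieties among symplectic singularities, Selecta Math. (2026) 32:4
\vspace{0.1cm}

[Part II] Namikawa, Y.: Towards a characterization of toric hyperk\"{a}hler varieties among symplectic singularities II, arXiv:2603.27454
\vspace{0.1cm}

[AFKKZ] Arzhantsev, I., Flenner, H., Kaliman, S., Kutzschebauch, F., Zaidenberg, M.: Flexible varieties and automorphism groups, Duke Math. J. {\bf 162} (2013), 767--823
\vspace{0.1cm}

[BB] Bia{\l}ynicki-Birula, A.: Some theorems on actions of algebraic groups, Ann. of Math. {\bf 98} (1973), 480--497
\vspace{0.1cm}

[BK] Bezrukavnikov, R., Kaledin, D.: Fedosov quantization in algebraic context, Mosc. Math. J. {\bf 4} (2004), 559--592
\vspace{0.1cm}

[BKK] Bogomolov, F., Karzhemanov, I., Kuyumzhiyan, K.: Unirationality and existence of infinitely transitive models, arXiv:1204.0862
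\vspace{0.1cm}

[BPW] Braden, T., Proudfoot, N., Webster, B.: Quantizations of conical symplectic resolutions I: local and global structure, Ast\'{e}risque {\bf 384} (2016), 1--73
\vspace{0.1cm}

[Lo] Losev, I.: Isomorphisms of quantizations via quantization of resolutions, Adv. Math. {\bf 231} (2012), 1216--1270
\vspace{0.1cm}

[Na 1] Namikawa, Y.: Flops and Poisson deformations of symplectic varieties, Publ. Res. Inst. Math. Sci. {\bf 44} (2008), 259--314; corrections and addendum, arXiv:2601.01131
\vspace{0.1cm}

[Na 2] Namikawa, Y.: Poisson deformations of affine symplectic varieties, Duke Math. J. {\bf 156} (2011), 51--85
\vspace{0.1cm}

[Na 3] Namikawa, Y.: Poisson deformations and birational geometry, J. Math. Sci. Univ. Tokyo {\bf 22} (2015), 339--359 (numbering as in arXiv:1305.1698)
\vspace{0.1cm}

[Sa] Saltman, D.: Noether's problem over an algebraically closed field, Invent. Math. {\bf 77} (1984), 71--84
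\vspace{0.1cm}

[Sc] Schofield, A.: Birational classification of moduli spaces of representations of quivers, Indag. Math. {\bf 12} (2001), 407--432
\vspace{0.1cm}

[Zh] Zhang, Q.: Rational connectedness of log $\mathbf{Q}$-Fano varieties, J. Reine Angew. Math. {\bf 590} (2006), 131--142

\end{document}
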